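\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}

\title{The Stokes conjecture for interfacial waves of extreme form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Stokes conjecture for periodic gravity waves on the interface between two irrotational fluids. In every singular limit of symmetric monotone waves one of the fluids forms a corner of $120^\circ$, and a stagnant drop of the same fluid touches the vertex with a horizontal tangent. This is the limiting form predicted by numerical studies. The result holds for all density ratios and for layers of finite or infinite depth, and such limits always exist. The base of an isolated drop has the form $y=|x|^{10+o(1)}$, and for a small density ratio $\rho_-/\rho_+$ the drop has diameter $(\rho_-/\rho_+)^{2/3+o(1)}$. The main new tool is a maximum principle for the flow angle, which shows that a stagnant drop cannot end in a cusp.
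\end{abstract}

\maketitle

\section{Introduction}

In 1880 Stokes \cite{Stokes} argued that the family of periodic water waves terminates at a wave with sharp crests. His conjecture consists of two statements:
\begin{itemize}
\item[(i)] smooth waves approach a singular limiting wave;
\item[(ii)] its singularity is a stagnation point at which the water forms a corner of $120^\circ$.
\end{itemize}
Part (i) is due to Toland \cite{Toland}, and part (ii) to Amick, Fraenkel and Toland \cite{AFT} and Plotnikov \cite{Plotnikov}. Varvaruca and Weiss \cite{VW11,VW12} found a local approach to (ii) that also applies to flows with vorticity. Kozlov and Lokharu constructed highest waves with vorticity \cite{KL23} and, assuming (ii), obtained the asymptotics of the profile near the crest \cite{KL21}.

In all these works the motion of the air is ignored. This is not a harmless simplification at the crest. An upper fluid of any positive density would have infinite speed at the tip of a Stokes corner, which Bernoulli's law forbids. Thus the extreme form must be different for water under air, and for internal waves in a two-layer fluid.

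The search for this form began with computations. Holyer \cite{Holyer} followed the waves up to a vertical tangent, Saffman and Yuen \cite{SY} conjectured that they continue until the interface touches itself, and Meiron and Saffman \cite{MS} computed overhanging waves. Different limiting scenarios were then proposed by Turner and Vanden-Broeck \cite{TVB} and by Grimshaw and Pullin \cite{GP}. The computations of Maklakov and Sharipov \cite{Mak} and of Guan, Vanden-Broeck, Wang and Dias \cite{GVW,GVWD} led to a precise conjecture: the corner of $120^\circ$ survives, but it is shielded by a closed drop of stagnant fluid that rests on its vertex.

Rigorous results stop well short of this picture. Global branches of solitary and periodic interfacial waves were constructed by Amick and Turner \cite{AT} and by Sun \cite{Sun}. Chen, Walsh and Wheeler \cite{CWW} proved that a branch of internal fronts develops a vertical tangent, using free boundary techniques at points where both fluids might stagnate. Local singular profiles of two-phase flows with gravity were studied by Du and Ji \cite{DJ}.

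In the present paper we prove the conjecture for periodic waves. The central issue is part (ii). In one fluid a loss of regularity forces stagnation, and then scaling dictates the angle. In two fluids a neck could also close tangentially while the outer fluid passes it at a positive speed. Even at a stagnation point there is a second homogeneous solution, in which both fluids move and fill three sectors of $120^\circ$. Both singularities are consistent with the local equations, and in both a stagnant drop ends in a cusp. We exclude them by a global argument (Theorem \ref{thm:drop}), and then find the asymptotics of the drop. Solitary and non-symmetric waves are not considered.

\section{Statement of the problem}

Two ideal fluids of densities $\rho_+>\rho_->0$ occupy regions $\Omega_+$ (below) and $\Omega_-$ (above), separated by a smooth simple periodic curve $\Gamma$ that may overhang. Each layer is either infinitely deep or bounded by a horizontal wall, and there is no surface tension. In the frame of the wave both flows are steady and irrotational, with stream functions $\psi_\pm$ vanishing on $\Gamma$. The pressure is continuous if
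\[
\tfrac12\rho_+|\nabla\psi_+|^2-\tfrac12\rho_-|\nabla\psi_-|^2+g(\rho_+-\rho_-)y=\mathrm{const}\quad\text{on }\Gamma .
\]
We scale the period to $2\pi$, choose the level $y=0$ so that the constant vanishes, and absorb the coefficients into a single function $\psi$. Let $q=|\nabla\psi|$, let $q_\pm$ be its traces on $\Gamma$, and let $2\pi a_\pm$ be the integral of $q_\pm$ over one period of $\Gamma$. The problem becomes
\begin{subequations}\label{sys}
\begin{alignat}{2}
&\Delta\psi=0,\quad \pm\psi>0 &\qquad&\text{in }\Omega_\pm,\\
&\psi=0,\quad q_+^2-q_-^2=-2y &&\text{on }\Gamma,\label{bern}\\
&\psi=\pm a_\pm d_\pm &&\text{on the wall of }\Omega_\pm,\ \text{if }d_\pm<\infty,\\
&\nabla\psi\to(0,-a_\pm) &&\text{as }y\to\mp\infty,\ \text{if }d_\pm=\infty .
\end{alignat}
\end{subequations}
The conformal depths $d_\pm\in(0,\infty]$ are fixed throughout, while the heights of the walls are unknown. The remaining parameter is
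\[
\sigma=a_-/a_+\in(0,\infty).
\]
When the layers have the same mean speed, $\sigma^2=\rho_-/\rho_+$. Other values describe a wind or a current.

We orient $\Gamma$ from left to right, with arclength $s$, tangent $(\cos\theta,-\sin\theta)$ and normal $n=(\sin\theta,\cos\theta)$. A solution is a \emph{Stokes wave} if it is even in $x$ and $0<\theta<\pi$ inside the arc $\gamma\subset\Gamma$ that joins the crest $(0,y_c)$ to the trough $(\pi,y_t)$. Thus $\gamma$ is a graph over the $y$-axis. The map
\begin{equation}\label{flip}
\psi(x,y)\mapsto-\psi(\pi-x,-y)
\end{equation}
preserves this class and exchanges the two fluids, together with their parameters. We write $z=(x,y)=x+iy$ and $\psi^\pm=\max(\pm\psi,0)$, and we use polar coordinates $x=r\sin\varphi$, $y=r\cos\varphi$. The Stokes corner flow is
\[
\psi_S=\tfrac23r^{3/2}\cos\tfrac32(\varphi-\pi)\ \ \text{for }|\varphi-\pi|<\tfrac\pi3,\qquad \psi_S=0\ \ \text{elsewhere}.
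\]

A sequence of Stokes waves with $\sigma_j\to\sigma\in(0,\infty)$ \emph{converges} if $a_\pm,y_c,y_t$ and the walls converge, $\psi_j\to\psi$ locally uniformly, and $\gamma_j\to\gamma$ in the Hausdorff distance. We call the limit a \emph{limit wave} and keep the same notation for it. A limit wave is \emph{extreme at the crest} if it has the following properties.
\begin{itemize}
\item[(E1)] We have $y_t<0<y_c$. Off the line $y=0$ the set $\Gamma$ is a smooth curve on which \eqref{bern} holds, and $\gamma$ is a graph $x=X(y)$. On $(y_t,0)\cup(0,y_c)$ the function $X$ is smooth and $0<X<\pi$.
\item[(E2)] The moving heavy fluid forms a corner of $120^\circ$:
\[
X(0-)=0,\qquad X'(0-)=-\sqrt3,\qquad r^{-3/2}\psi(rz)\to\psi_S(z)\ \text{ as }r\to0 .
\]
\item[(E3)] The heavy fluid in the drop $K=\overline{\{0<y<y_c,\ |x|<X(y)\}}$ is at rest, that is, $\psi=0$ on $K$. The base of the drop is horizontal: $X(y)/y\to\infty$ as $y\to0+$.
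\end{itemize}
It is \emph{extreme at the trough} if its image under \eqref{flip} is extreme at the crest. In either case we call it \emph{extreme}.

\begin{theorem}\label{thm:main}
Every sequence of Stokes waves with $\sigma_j\to\sigma\in(0,\infty)$ has a convergent subsequence. For a convergent sequence, either a subsequence of the interfaces converges smoothly to a horizontal line or to the interface of a Stokes wave, or the limit wave is extreme.
\end{theorem}

There are therefore three possible singular forms; compare the three types of limiting profiles computed in \cite{GVW}. A wave that is extreme at both crest and trough consists of two classical one-fluid extreme waves, one of them upside down, with stagnant fluid between them. The other two forms are exchanged by \eqref{flip}.

\begin{theorem}\label{thm:asymp}
{\rm(a)} If a wave is extreme at the crest only, then $\gamma$ meets $y=0$ only at the origin, and
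\[
y=X(y)^{10+o(1)}\quad\text{as }y\to0+ .
\]
{\rm(b)} For small $\sigma$ every extreme wave is extreme at the crest only, and uniformly among these waves
\[
\operatorname{diam}K=\sigma^{4/3+o(1)}\quad\text{as }\sigma\to0 .
\]
\end{theorem}

\begin{theorem}\label{thm:exist}
For all $\sigma$ and $d_\pm$ there is an extreme wave. It is a limit of waves from a connected set of Stokes waves that bifurcates from a flat interface.
\end{theorem}

We do not decide which of the three forms occurs when $\sigma$ is of order one. The proofs occupy the remaining sections. Unless stated otherwise, the constants $c,C>0$ depend only on $d_\pm$, and not on $\sigma$.

\section{Regularity}

\subsection{The flow angle}
Consider a Stokes wave. The complex potential maps each layer conformally onto a strip or a half-plane. Hence $q>0$, and $\theta$ extends continuously to both layers by $\nabla\psi=-q(\sin\theta,\cos\theta)$, with $\log q+i\theta$ holomorphic off $\Gamma$. The function $\theta$ is odd in $x$ and vanishes on $x=0$, on $x=\pi$, and on the walls or at infinity. So $0<\theta<\pi$ inside the fluid for $0<x<\pi$, and $\psi$ decreases in $x$ there.

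Since $\partial_n\theta=\partial_s\log q$, differentiating \eqref{bern} gives
\begin{equation}\label{trans}
q_+^2\partial_n\theta_+-q_-^2\partial_n\theta_-=q_+\partial_sq_+-q_-\partial_sq_-=\sin\theta\quad\text{on }\Gamma .
\end{equation}
Off $\Gamma$ we have $\nabla q\cdot\nabla\theta=0$ and thus $\operatorname{div}(q^2\nabla\theta)=0$. Therefore
\begin{equation}\label{weak}
\int q^2\nabla\theta\cdot\nabla\zeta=\int_\Gamma\zeta\sin\theta\,ds
\end{equation}
for Lipschitz $\zeta$ with compact support between the walls. Replacing $\zeta$ by $\theta\zeta^2$ we get
\begin{equation}\label{cacc}
\int|\nabla q|^2\zeta^2=\int q^2|\nabla\theta|^2\zeta^2\le4\pi^2\int q^2|\nabla\zeta|^2+2\pi\int_\Gamma\zeta^2|dy| .
\end{equation}
Here $\nabla q$ is taken off $\Gamma$. Note that a horizontal line meets $\Gamma$ at most twice per period.

\begin{lemma}\label{l:cross}
Let $Q_r\subset Q_{3r}$ be concentric squares of sides $2r$ and $6r$, parallel to the axes, in the part of the fluid where $0<x<\pi$. If a subarc of $\gamma$ runs inside $Q_r$ from its left side to its right side, then $\sup_{Q_{3r}}|\psi|\ge cr^{3/2}$.
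\end{lemma}
\begin{proof}
Replacing $\zeta$ by $\zeta^2/\theta$ in \eqref{weak} gives $\int_\gamma\theta^{-1}\sin\theta\,\zeta^2ds\le\int q^2|\nabla\zeta|^2$. Take a standard cut-off function equal to $1$ on $Q_r$ and supported in $Q_{2r}$. The left side is at least $2r$, because $\theta^{-1}\sin\theta\ge\max(\cos\theta,0)$. The right side is at most $Cr^{-2}\sup_{Q_{3r}}\psi^2$, by Caccioppoli's inequality for the subharmonic function $|\psi|$.
\end{proof}

\subsection{Global bounds}

\begin{lemma}\label{l:bounds}
Every Stokes wave satisfies $c\le a_++a_-\le C$, $|y_c|+|y_t|\le C$, $q\le C$ and
\begin{equation}\label{linear}
a_+(y_t-y)\le\psi^+\le a_+(y_c-y)^+,\qquad a_-(y-y_c)\le\psi^-\le a_-(y-y_t)^+ .
\end{equation}
There is $r_0=r_0(d_\pm)\in(0,\frac1{10})$ such that the walls are at distance at least $10r_0$ from $\Gamma$.
\end{lemma}
\begin{proof}
Suppose that the trough is at distance $\delta<1$ from the bottom. Each circle of radius $r\in(\delta,1)$ about the point of the bottom below it meets $\Gamma$, so $\int q^2ds\ge a_+^2d_+^2/(\pi r)$ over its part in $\Omega_+$. The integral of $q^2$ over a period of $\Omega_+$ is $2\pi a_+^2d_+$. Hence $d_+\log(1/\delta)\le2\pi^2$. The upper wall is treated by \eqref{flip}.

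Regard $y$ in $\Omega_+$ as a $2\pi$-periodic harmonic function of the conformal variables $(\alpha,\beta)$, where $\beta=\psi/a_+\in(0,d_+)$. Its mean over $\alpha$ is $m-\beta$ for some $m\in[y_t,y_c]$. The bounded harmonic functions
\[
v_1=y_c-y-\Big(1+\frac{y_c-m}{d_+}\Big)\beta,\qquad v_2=y-y_t+\Big(1-\frac{m-y_t}{d_+}\Big)\beta
\]
are nonnegative for $\beta=0$ and vanish on the bottom, if there is one. So they are nonnegative, which gives \eqref{linear} for $\psi^+$. They vanish at the crest and at the trough respectively. By the Harnack and Hopf lemmas their $\beta$-derivatives at these points are at least $c(y_c-m)$ and $c(m-y_t)$. Since $y_\beta=-a_+/q_+$ there,
\[
a_+/q_+(0,y_c)\ge1+c(y_c-m),\qquad a_+/q_+(\pi,y_t)\le1-c(m-y_t).
\]
With $H=y_c-y_t$ this yields $q_+^2(\pi,y_t)-q_+^2(0,y_c)\ge ca_+^2\min(H,1)$. The corresponding statements in $\Omega_-$ follow from \eqref{flip}. Now \eqref{bern} gives
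\[
2H\ge c(a_+^2+a_-^2)\min(H,1),\qquad -2y_c\le a_+^2-a_-^2\le-2y_t .
\]
On the other hand,
\[
cH^{3/2}\le\int_\gamma\sqrt{2|y|}\,ds\le\int_\gamma(q_++q_-)\,ds=\pi(a_++a_-).
\]
Thus $a_\pm$, $H$, $y_c$ and $y_t$ are bounded. If $a_++a_-$ were very small, then so would be $H$, and Lemma \ref{l:cross} with $r=r_0$ would contradict \eqref{linear}.

Finally, let $z\in\Gamma$. By the monotonicity formula of \cite{ACF}, the quantity
\[
r^{-4}\int_{B_r(z)}|\nabla\psi^+|^2\int_{B_r(z)}|\nabla\psi^-|^2
\]
is nondecreasing in $r$. It is bounded at $r=r_0$, so $q_+q_-\le C$. By \eqref{bern} both $q_\pm$ are bounded. The maximum principle for $\log q$, whose normal derivative vanishes on the walls, gives $q\le C$.
\end{proof}

This proves the first assertion of Theorem \ref{thm:main}.

\subsection{Regularity away from stagnation}
We use the following Schauder estimate. Let $\Gamma\cap B_1$ be a single $C^{k,\alpha}$ graph through the centre, $k\ge1$. Let $\vartheta$ be bounded, continuous and harmonic off $\Gamma$, with
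\begin{equation}\label{T}
w_+\partial_n\vartheta_+-w_-\partial_n\vartheta_-=f,\qquad w_\pm\ge0,\quad w_++w_-\ge c,\quad w_\pm,f\in C^{k-1,\alpha}.
\end{equation}
Then the $C^{k,\alpha}$ norms of $\vartheta_\pm$ in $B_{1/2}$ are controlled by $\sup|\vartheta|+\|f\|_{C^{k-1,\alpha}}$. Indeed, flatten $\Gamma$, reflect one side and freeze the coefficients. This gives a Dirichlet problem for $\vartheta_+-\vartheta_-$ and a Neumann problem for $w_+\vartheta_++w_-\vartheta_-$, and the usual perturbation argument applies \cite{ADN}.

The next statement does not assume that different arcs of $\Gamma$ stay apart.

\begin{proposition}\label{p:reg}
Suppose that in a disc $B_{2r}$ between the walls, $r\le\frac12$, we have $q\le M\mu$, that $q_++q_-\ge\mu$ on $\Gamma\cap B_{2r}$, and that $r\le M\mu^2$. Then
\[
|\partial_s^k\theta|+\mu^{-1}|\partial_s^kq_\pm|\le C(k,M)r^{-k}\quad\text{on }\Gamma\cap B_r .
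\]
If $q_\pm(z)\ge\delta\mu$ at $z\in\Gamma\cap B_r$, then $\Omega_\pm$ contains a one-sided neighbourhood of $z$ of radius $c(\delta,M)r$.
\end{proposition}
\begin{proof}
Rescale so that $r=\mu=1$. The right side of \eqref{trans} and the last term of \eqref{cacc} acquire a factor $g\le M$. Constants in this proof depend on $M$.

\emph{Step 1.} Suppose that $|\theta_s|\le2$ and that $\Gamma$ is a single graph in a disc of fixed size. Then $\psi$ is bounded in $C^{1,\alpha}$ on each side in a smaller disc, so $q_\pm$ are bounded in $C^\alpha$. By \eqref{trans} and the estimate for \eqref{T}, $\theta$ is bounded in $C^{1,\alpha}$, and so $\Gamma$ is bounded in $C^{2,\alpha}$. Iteration bounds all derivatives.

\emph{Step 2.} Suppose only that $|\theta_s|\le2$ in the unit disc about $z\in\Gamma$. Arcs of $\Gamma$ do not cross. So those passing close to $z$ are ordered graphs, with bounded second derivatives, over a fixed interval of the tangent at $z$. Let $e_\pm(z)$ be the distance along the normal from $z$ to the next arc on the side $\Omega_\pm$, truncated at a small constant $e_0$.

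Suppose that $e=e_+(z)<e_0$. The gap $h>0$ between the two graphs satisfies $|h''|\le C$, hence $|h'|\le C\sqrt h$ near $z$. So the graphs bound a channel of width comparable to $e$ and length $c\sqrt e$, on whose sides $\psi=0$. Consequently $|\psi|\le C\exp(-c/\sqrt e)$ in the middle half of the channel, and $q_+(z)\le Ce^{-1}\exp(-c/\sqrt e)$. The same holds on the other side. This proves the last assertion when the curvature is bounded.

One of $q_\pm(z)$, say $q_-(z)$, is at least $\frac12$. Then $e_-(z)\ge c$. By the $C^{1,\alpha}$ estimate, $q_-\ge\frac14$ and $e_-\ge c$ on an arc of fixed length around $z$. At each point of this arc we apply Step 1 on the scale $e=\min(e_+,e_-)$, followed by the Dirichlet estimates in $\Omega_+$. For small $e$ this gives
\[
|\partial_s^kq_+|\le C_ke^{-k-1}\exp(-c/\sqrt e),
\]
so all derivatives of $q_+$ are bounded on the arc, whatever $e$ is. By Bernoulli's law the same is true for $q_-$. The Neumann condition $\partial_n\theta_-=\partial_s\log q_-$ and iteration now bound all derivatives of $\theta$, up to the boundary in $\Omega_-$.

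\emph{Step 3.} It remains to bound $|\theta_s(z)|(\frac32-|z|)$ on $\Gamma\cap B_{3/2}$. Suppose that its maximum tends to infinity along a sequence. We dilate about the maximum points, keeping the speeds unchanged, so that $|\theta_s(0)|=1$ and $|\theta_s|\le2$ in discs exhausting the plane. Then $g\to0$. With a logarithmic cut-off function, \eqref{cacc} gives
\[
\int_{B_1}q^2|\nabla\theta|^2\le\frac C{\log R}+CgR\qquad\text{for each fixed }R>2,
\]
so the left side tends to zero. By Step 2, on one side of the origin $q\ge c$ and $\theta$ is bounded in $C^2$ in a neighbourhood of fixed size. Hence $\theta_s(0)\to0$, a contradiction.
\end{proof}

\subsection{A Harnack inequality on the stagnation level}
The next proof begins by approximating the Hopf differential by holomorphic functions. This device was used for one-phase problems in \cite{DHN,DYZ}.

\begin{proposition}\label{p:harnack}
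Suppose that $y_t-r_0\le0\le y_c+r_0$. Then for every disc $B_r$ centred on $y=0$ with $r\le r_0$,
\[
\sup_{B_r}q^2\le C\Big(r+\inf_{B_r}q^2\Big).
\]
\end{proposition}
\begin{proof}
Let $\chi$ be the indicator function of $\Omega_+$. The function $\Phi=q^2e^{2i\theta}$ is holomorphic off $\Gamma$, and \eqref{bern} gives
\[
\partial_{\bar z}\Phi=2y\,\partial_z\chi=\partial_z(2y\chi)+i\chi .
\]
By the $L^2$ bounds for the Beurling and Cauchy transforms, on a concentric disc $B_\varrho$, $\varrho\le8r_0$, the function $\Phi$ differs from a holomorphic one by $O(\varrho)$ in quadratic mean. Let $E(\varrho)$ be the distance in quadratic mean on $B_\varrho$ from $\Phi$ to the complex affine functions. Then $E(t\varrho)\le Ct^2E(\varrho)+C\varrho/t$ for $t\le\frac12$. Fixing a small $t$ and using $q\le C$, we obtain $E(\varrho)\le C\varrho$.

The scaling $\psi\mapsto r^{-3/2}\psi(rz)$ about the centre preserves \eqref{bern}. So we may assume that $r=1$ and $\|\Phi-A\|_{L^2(B_8)}\le C$ with $A$ affine. Put
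\[
N=1+\max_{B_8}|A|,\qquad F=q^2+y\operatorname{sgn}\psi,\qquad h=(F+7)^{1/2}-(|A|+1)^{1/2}.
\]
By \eqref{bern}, $F$ is continuous across $\Gamma$. In $L^2(B_6)$ we have $\|h\|\le C$, and $\|\nabla h\|\le CN^{1/2}$ by \eqref{cacc}. Choose one of the annuli $1<|z|<2$ and $4<|z|<5$ on which $|A|\ge c(N-1)$. The one-dimensional Sobolev inequality provides a circle in this annulus on which
\[
h^2\le C(\|h\|^2+\|h\|\,\|\nabla h\|)\le CN^{1/2}.
\]
On this circle $F\le CN$, and $F\ge cN$ if $N$ is large. It suffices to carry both bounds inside, up to a factor $2$.

Let $m\ge10$. Inside the circle put $v=\min\{(F-m)^+,m\}$ if $F\le m$ on the circle, and $v=\min\{(2m-F)^+,m\}$ if $F\ge2m$ on it. The field
\[
q^{-2}\big(\nabla F-(0,\operatorname{sgn}\psi)\big)
\]
is the rotated gradient of the Lipschitz function $2\theta$, so it is divergence free. We test it with $(v-k)^+$, $k\ge0$. Since $m/2\le q^2\le3m$ wherever $\nabla v\ne0$, we get
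\[
\int|\nabla(v-k)^+|^2\le6\,|\{v>k\}| .
\]
Stampacchia's iteration \cite{KS} gives $v\le C_1$ with an absolute constant. For $m>C_1$ this means $F<2m$ in the first case and $F>m$ in the second.
\end{proof}

\section{Stagnant drops}

This section contains the main step of the proof. Consider a limit wave and put $U=\psi^-$. The function $U$ is even, periodic, nondecreasing in $x\in[0,\pi]$, harmonic where positive, and zero on the $y$-axis below the crest. It satisfies \eqref{linear} with $a_->0$, and is constant on the upper wall if there is one.

By a \emph{stagnant drop} we mean a set
\[
K=\{|x|\le X(y),\ y_0\le y\le y_c\},\qquad 0\le y_0<y_c,
\]
with the following properties. The function $X$ is continuous, vanishes at $y_0$ and $y_c$, and satisfies $0<X<\pi$ in between. The boundary of $K$ is smooth except at $P=(0,y_0)$, and $U=0$ on $K$. On the arc $\gamma_K=\partial K\cap\{x>0\}$, oriented from the crest to $P$, we have $0<\theta<\pi$ and $q_-=\partial_nU=\sqrt{2y}$.

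\begin{theorem}\label{thm:drop}
For every stagnant drop $y_0=0$, and $X(y)/y$ does not tend to zero as $y\to0+$.
\end{theorem}

The proof is in the tradition of comparison methods for free streamlines \cite{Serrin52}, but it compares flow angles rather than stream functions. We first remove the unknown part of the interface from the problem. Then we confine the drop to a wedge of $120^\circ$, and finally to a shrinking family of explicit drops.

\subsection{Reduction to a model flow}
Let $G$ be the plane with $K$ and the vertical ray below $P$ removed, and let $G_+=G\cap\{x>0\}$. Let $\xi$ map the exterior of $K$ conformally onto $|\xi|>1$, taking the $y$-axis above the crest to $(1,\infty)$. Then
\[
U^*=\operatorname{Re}(\xi^{1/2}-\xi^{-1/2})
\]
is even, positive and harmonic in $G$, vanishes on $\partial G$, and is $O(|z|^{1/2})$ at infinity. We extend it by zero.

For $t>0$ the function $U^*(2t-x,y)-U^*(x,y)$ is subharmonic in $G\cap\{x>t\}$ and nonpositive on the boundary. By the Phragm\'en--Lindel\"of principle it is nonpositive. Hence $U^*_x>0$ in $G_+$, and
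\[
\nabla U^*=q^*(\sin\theta^*,\cos\theta^*)
\]
with a harmonic function $\theta^*\in(0,\pi)$. It equals $0$ above the crest, $\theta$ on $\gamma_K$, and $\pi/2$ below $P$.

\begin{lemma}\label{l:ratio}
The ratio $q_-/q^*$ is nonincreasing along $\gamma_K$. Consequently
\begin{equation}\label{ineq}
2y\,\partial_n\theta^*\ge-\sin\theta\quad\text{on }\gamma_K .
\end{equation}
\end{lemma}
\begin{proof}
Let $z_1\in\gamma_K$, $0<t<(q_-/q^*)(z_1)$ and $w=U-tU^*$. Let $Y$ be the height of the upper wall. If there is none, take $Y>y_c$ so large that $w>0$ on $[0,\pi]\times\{Y\}$. Consider the component of $\{w>0\}$ in $\{0<x<\pi,\ y<Y\}$ adjacent to $z_1$. It is bounded, and $w$ is harmonic in it. Where $w>0$ we have $w_x=0$ on $x=0$ and $w_x\le0$ on $x=\pi$. By Hopf's lemma the maximum of $w$ over the closure of the component lies on $y=Y$.

Thus a simple arc in the component joins $z_1$ to a point $(x_1,Y)$, $0<x_1<\pi$, where $w>0$. We have $w>0$ on $[0,x_1]\times\{Y\}$, because $w$ decreases in $x$ along a wall. The arc, this segment, the $y$-axis and the part of $\gamma_K$ above $z_1$ bound a Jordan domain $J$. Any zero of $U$ in $\{0<x<\pi\}$ that is not on $\partial J$ can be moved left and then down within the zero set without meeting $\partial J$. So $U>0$ in $J$ and $w$ is harmonic there. On $\partial J$ we have $w\ge0$, except possibly on the axis, where $w_x=0$. Hence $w\ge0$ in $J$, and $q_-/q^*\ge t$ on $\gamma_K$ above $z_1$.

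It follows that $\partial_n\theta^*=\partial_s\log q^*\ge\partial_s\log q_-=-\sin\theta/(2y)$.
\end{proof}

Assume that Theorem \ref{thm:drop} is false. From now on we use only \eqref{ineq}, which remains true if the origin is moved up to any point of the axis below $P$. If $y_0>0$, we move it to a point slightly below $P$. Otherwise $X(y)=o(y)$ and we leave it in place. In both cases, in the new coordinates,
\begin{equation}\label{contra}
y_c>2y_0\ge0,\qquad\text{and }\varphi\to0\text{ at both ends of }\gamma_K .
\end{equation}
We will apply the maximum principle to bounded harmonic functions in $G_+$, for which finitely many boundary points, including infinity, may be ignored.

\subsection{Confinement to a wedge}

\begin{lemma}\label{l:wedge}
We have $\varphi_m:=\max_{\gamma_K}\varphi<\pi/3$.
\end{lemma}
\begin{proof}
Put $\Theta=\theta^*+\varphi/2$. On $\gamma_K$ we have $r\partial_n\varphi=\sin(\theta-\varphi)$ and $r\partial_s\varphi=\cos(\theta-\varphi)$. By \eqref{ineq},
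\begin{equation}\label{Theta}
2y\,\partial_n\Theta\ge-\sin\theta+\cos\varphi\sin(\theta-\varphi)=-\sin\varphi\cos(\theta-\varphi).
\end{equation}
Where $\varphi=\varphi_m$ we have $\theta=\varphi_m+\pi/2$. Hence $M=\sup_{\gamma_K}\Theta\ge\frac\pi2+\frac32\varphi_m$.

Suppose that $\varphi_m\ge\pi/3$. Then $\Theta\ge\pi$ at that point, while $\limsup\Theta\le\pi$ at the ends of $\gamma_K$ and $\Theta\le\pi$ on the rest of $\partial G_+$. So $\Theta$ attains its supremum $M$ over $G_+$ at a point of $\gamma_K$, and $\partial_n\Theta<0$ there by Hopf's lemma. But at this point $\theta-\varphi=M-\frac32\varphi\in[\frac\pi2,\pi)$, which contradicts \eqref{Theta}.
\end{proof}

\subsection{A family of barriers}
For $R>y_0$ let $(r_R,\varphi_R)$ be polar coordinates about $(0,R)$, so that $r_Re^{i\varphi_R}=re^{i\varphi}-R$. For $x>0$ put
\[
\theta_R=\varphi_R-\tfrac12\varphi\in(0,\pi),\qquad k=2\cos\varphi-1 .
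\]
By Lemma \ref{l:wedge}, on $\gamma_K$ the function $k$ is less than $1$ and has a positive lower bound. We call $R>y_0$ \emph{admissible} if $\theta\le\theta_R$ on $\gamma_K$.

\begin{lemma}\label{l:tear}
If $R$ is admissible, then $r<2Rk$ on $\gamma_K$. In particular $y_c\le2R$.
\end{lemma}
\begin{proof}
Put $\varrho=r/R$, $\tau=\varrho^{1/2}e^{i\varphi/2}$, $t=2\operatorname{Re}\tau$ and
\[
V=\operatorname{Re}\Big(2\tau+\log\frac{\tau-1}{\tau+1}\Big)=t-\operatorname{artanh}\frac t{1+\varrho}.
\]
Differentiation gives $\nabla V=|\nabla V|(\sin\theta_R,\cos\theta_R)$. So $\partial_sV=|\nabla V|\sin(\theta_R-\theta)\ge0$ along $\gamma_K$. At the end point $P$ we have $\tau\in[0,1)$ and $V=2\tau-2\operatorname{artanh}\tau\le0$. Hence $V\le0$ on $\gamma_K$. Together with Lambert's continued fraction for $t\coth t$, this gives
\[
1+\varrho\le t\coth t<1+\frac{t^2}{3+T},\qquad T=\frac{t^2}{5+t^2/7}.
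\]
Since $t^2=\varrho(3+k)$, we obtain $T<k<1$. Then $t^2<35/6$, and so $k>T>t^2/6>\varrho/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:drop}]
Suppose that $R>y_0$ is not admissible. The function $\theta^*-\theta_R=\Theta-\varphi_R$ is nonpositive on the vertical parts of $\partial G_+$, and by \eqref{contra} its upper limits at the ends of $\gamma_K$ are nonpositive. So it has a positive maximum at some $z_R\in\gamma_K$. By Hopf's lemma and \eqref{Theta},
\begin{equation}\label{bad}
\theta>\theta_R\quad\text{and}\quad D_R(\theta)>0\qquad\text{at }z_R,
\end{equation}
where
\[
D_R(\vartheta)=\sin\varphi\cos(\vartheta-\varphi)+\frac{2y}{r_R}\sin(\vartheta-\varphi_R).
\]
Using $r_R\cos(\varphi_R-\frac32\varphi)=r\cos\frac\varphi2-R\cos\frac{3\varphi}2$, we compute
\begin{equation}\label{D}
D_R(\theta_R)=\frac{\sin(\varphi/2)}{r_R}\big[r(1-\cos\varphi)-Rk(1+\cos\varphi)\big],\qquad
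D_R(\pi)=xy\Big(\frac2{r_R^2}-\frac1{r^2}\Big).
\end{equation}
For large $R$ both quantities are negative on all of $\gamma_K$. Since $D_R$ is a linear combination of $\sin\vartheta$ and $\cos\vartheta$, it is then negative on $[\theta_R,\pi]$, and \eqref{bad} is impossible. So all large $R$ are admissible.

Let $R_*$ be the infimum of the admissible numbers. By Lemma \ref{l:tear} and \eqref{contra}, $R_*\ge y_c/2>y_0$, and by continuity $R_*$ is admissible. Let $R$ increase to $R_*$; constants may now depend on $K$.

The points $z_R$ stay away from $(0,R_*)$. Otherwise $(0,R_*)$ is the crest and $r_R\to0$ along a sequence. Then $\theta+\varphi/2\le Cx<x/r_R\le\varphi_R$ at $z_R$, contrary to \eqref{bad}. Since $\partial_R\varphi_R=x/r_R^2$, it follows that
\[
0<\theta-\theta_R\le\theta_{R_*}-\theta_R\le C(R_*-R)x\quad\text{at }z_R .
\]
We have $\cos\varphi>\frac12$ and $R_*k>r/2$. So for $R$ close to $R_*$ the bracket in \eqref{D} is less than $-r/5$, and $D_R(\theta_R)\le-x/(10r_R)$. As $|\partial_\vartheta D_R|\le C/r_R$, we conclude that
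\[
D_R(\theta)\le\Big(C(R_*-R)-\frac1{10}\Big)\frac x{r_R}<0\quad\text{at }z_R .
\]
This contradicts \eqref{bad}.
\end{proof}

\section{The form of limit waves}

\subsection{Regular and singular points}
By a \emph{limit flow} we mean a locally uniform limit $\psi$ of rescaled Stokes waves $r_j^{-3/2}\psi_j(z_j+r_jz)$ with locally uniformly bounded gradients, together with the local Hausdorff limit $\Gamma$ of their interfaces. Here $z_j$ lie on $y=0$, the $r_j$ are bounded and the $\sigma_j$ are arbitrary. We write $q_j,\Gamma_j$ for the rescaled speeds and interfaces. Limit waves are limit flows. Near a point off $\Gamma$ the function $\psi$ is harmonic and does not change sign, so $\partial\{\psi\ne0\}\subset\Gamma\subset\{\psi=0\}$.

A point $z_0\in\Gamma$ is \emph{singular} if it lies on $y=0$ and $\psi(z)=o(|z-z_0|)$. Otherwise it is \emph{regular}. At a singular point Caccioppoli's inequality shows that $\inf_{B_r(z_0)}q_j\to0$ for every $r$. Hence Proposition \ref{p:harnack} gives
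\begin{equation}\label{growth}
\limsup_{j\to\infty}\,\sup_{B_r(z_0)}q_j^2\le Cr\quad\text{for small }r.
\end{equation}
For a limit wave this holds for all $r$, since $q_j\le C$. Conversely, let $z_0\in\Gamma$ lie on $y=0$, with $\liminf_j\inf_{B_r(z_0)}q_j=0$ for every $r$. Then the same proposition shows that $z_0$ is singular. So near a regular point on $y=0$ the speeds $q_j$ are bounded below.

Proposition \ref{p:reg} therefore applies near every regular point $z_0$. Along a subsequence, arcs of $\Gamma_j$ through points tending to $z_0$ converge smoothly, together with $q_\pm$, to a \emph{limit arc} on which \eqref{bern} holds. On a side where the limit of $q_\pm$ is positive, $\psi$ is smooth up to the arc, $\pm\psi>0$ and $|\nabla\psi|=q_\pm$ on the arc. In particular:
\begin{itemize}
\item[(R)] A point of $\Gamma$ with $y<0$ lies on $\partial\{\psi>0\}$, a point with $y>0$ lies on $\partial\{\psi<0\}$, and a regular point with $y=0$ lies on both.
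\end{itemize}

Let $z_0$ be singular, and translate it to the origin. We use the Weiss formula, as in \cite{VW11,CWW}. For a smooth wave, Rellich's identity and \eqref{bern} give
\[
\frac d{dr}\bigg(r^{-3}\int_{B_r}(q^2-2y\chi)-\frac32r^{-4}\int_{\partial B_r}\psi^2\bigg)
=2r^{-5}\int_{\partial B_r}\big(z\cdot\nabla\psi-\tfrac32\psi\big)^2 .
\]
We integrate this for the approximating waves. By \eqref{growth} and lower semicontinuity,
\begin{equation}\label{weiss}
\int_{B_r}|z|^{-5}\big(z\cdot\nabla\psi-\tfrac32\psi\big)^2\le C
\end{equation}
for small $r$, and for $r=r_0$ in a limit wave. Hence every \emph{blow-up}, that is, every subsequential limit $\psi_0$ of $r^{-3/2}\psi(rz)$ as $r\to0$, is homogeneous of degree $\frac32$. By \eqref{growth} and a diagonal argument it is again a limit flow, whose interface is the limit of $\Gamma/r$. The components of $\{\psi_0\ne0\}$ are sectors of $120^\circ$, which we call positive or negative according to the sign of $\psi_0$.

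We also recall a fact that follows by comparison with $r^\mu\cos\mu\varphi$, $\mu<\frac32$.
\begin{itemize}
\item[(C)] A nonnegative harmonic function in a truncated sector of opening greater than $120^\circ$ vanishes identically if it is $O(r^{3/2})$ at the vertex.
\end{itemize}

\begin{lemma}\label{l:interior}
Suppose that a limit flow is nonincreasing in $x$ near a singular point $z_0=(x_0,0)$. Then $\psi=o(|z-z_0|^{3/2})$. Near $z_0$ the double cone $3|y|>|x-x_0|$ does not meet $\Gamma$, and $\psi=0$ in it.
\end{lemma}
\begin{proof}
A positive sector of a blow-up is invariant under translations to the left. So its closure contains the negative half of the $x$-axis, and not the positive half. The opposite holds for a negative sector. A horizontal boundary ray consists of regular points, so by (R) it would bound sectors of both signs, which is impossible.

Thus there is at most one sector of each sign, and each has one boundary ray in $y>0$ and one in $y<0$. By (R), the upper ray of a positive sector bounds a negative one, and the lower ray of a negative sector bounds a positive one. If $\psi_0\ne0$, two sectors of $120^\circ$ would therefore fill the plane. So every blow-up is zero. By (R) its interface lies in $y=0$, and the remaining claims follow from (C).
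\end{proof}

\subsection{Necks}
For the rest of this section $\psi$ is a limit wave, so $a_\pm>0$. By \eqref{linear} and the maximum principle the sets $\{\psi>0\}$ and $\{\psi<0\}$ are connected. By \eqref{linear} the crest and the trough are regular points.

\begin{lemma}\label{l:flat}
If a limit arc has $\theta\in\{0,\pi\}$ at a regular point with $0<x<\pi$, then a subsequence of $\Gamma_j$ converges smoothly to a horizontal line.
\end{lemma}
\begin{proof}
At this point \eqref{trans} gives $q_+\partial_sq_+-q_-\partial_sq_-=0$. If $q_\pm=0$, the corresponding term vanishes. If $q_\pm>0$, the term $\pm q_\pm\partial_sq_\pm$ is $q_\pm^2$ times the outer normal derivative of $\theta$ at an extremum. So the two terms cannot have opposite signs, and both vanish. By Hopf's lemma $\theta$ is constant on a side where $q_\pm>0$.

Then $\psi$ is an affine function of $y$ on the connected set $\{\pm\psi>0\}$. By \eqref{linear}, $\psi^\pm=b\,(\pm(y_1-y))^+$ for some $b>0$ and $y_1$. Hence all points of $\Gamma$ on $y=y_1$ are regular, and the limit arc lies on this line, with $\theta=0$ and $q_\pm=b$. By Proposition \ref{p:reg} it can be continued in steps of fixed length, keeping these properties, until it has crossed $x=0$ and $x=\pi$. Since $\gamma_j$ meets these lines only at its ends, the claim follows.
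\end{proof}

We exclude this flat case from now on. Recall that $\gamma_j$ meets each horizontal line at most once. So if $(x_1,y_1)\in\gamma$ is regular and $0<x_1<\pi$, then the whole of $\gamma$ at heights near $y_1$ is one smooth graph $x=X(y)$. For the same reason, $\Gamma$ consists of one smooth arc per period at heights near $y_c$ and near $y_t$, and $y_t<y_c$.

Every horizontal slice of $\gamma$ is connected, because $\gamma$ is a limit of arcs monotone in $y$. Hence a slice at a height $y\ne0$ is a single point $(X(y),y)$, and $X$ is continuous for $y\ne0$.

A \emph{heavy neck} is a point $(0,y_0)\in\gamma$ with $y_0<y_c$. A \emph{light neck} is a point $(\pi,y_0)\in\gamma$ with $y_0>y_t$. Passing to a subsequence, each point off $\Gamma$ has a neighbourhood that is eventually contained in $\Omega_+$ or in $\Omega_-$, and we call the point heavy or light accordingly.

If there is no heavy neck, then $\psi>0$ at all heavy points. Indeed, a heavy point with $0\le x\le\pi$ is joined to $\{y<y_t\}$, off $\Gamma$, by moving left to the axis and then down. Likewise, if there is no light neck, then $\psi<0$ at all light points.

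\begin{lemma}\label{l:noneck}
If there are no necks, then a subsequence of $\Gamma_j$ converges smoothly to the interface of a Stokes wave.
\end{lemma}
\begin{proof}
We have $\psi\ne0$ off $\Gamma$, so by Lemma \ref{l:interior} there are no singular points with $0<x<\pi$. The other points of $\gamma$ are the crest and the trough. So all points are regular, and $q_++q_-$ is bounded below on $\gamma_j$. The lengths of $\gamma_j$ are then bounded, since $\int_{\gamma_j}(q_++q_-)\,ds\le C$. By Proposition \ref{p:reg} a subsequence converges smoothly. The limit meets $x=0$ and $x=\pi$ only at its ends, and has $0<\theta<\pi$ in between.
\end{proof}

\begin{lemma}\label{l:neck}
If there is a heavy neck, then it is unique and lies at the origin. Moreover $y_t<0<y_c$, and {\rm(E2)} and {\rm(E3)} hold.
\end{lemma}
\begin{proof}
Let $(0,y_0)$ be a heavy neck. By monotonicity in $x$ we have $\psi\le0$ on $y=y_0$, and by the maximum principle $\psi\le0$ for $y\ge y_0$. If $y_0<0$, then $\gamma$ has a point with $y_0<y<0$, contrary to (R). So heavy necks have nonnegative heights. By \eqref{flip}, light necks have nonpositive heights.

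Let $(0,y_0)$ now be the highest heavy neck. Then $0<X<\pi$ on $(y_0,y_c)$, and $\psi=0$ in the heavy region above $y_0$. Thus $q_+=0$ and $q_-^2=2y$ on its boundary. If $y_0>0$, then $X$ is continuous at $y_0$ and this region is a stagnant drop, contrary to Theorem \ref{thm:drop}. So $y_0=0$.

Since $q_j\to0$ inside the drop, the origin is singular. Hence $y_t<0$ by \eqref{linear}. The negative $y$-axis does not meet $\Gamma$, so $\psi>0$ on it.

A blow-up $\psi_0$ at the origin is even, nonpositive for $y\ge0$, and nonnegative on the $y$-axis. A positive sector lies in the lower half-plane, so it must be $|\varphi-\pi|<\pi/3$. A negative sector lies on one side of the $y$-axis and so has a boundary ray in $y<0$. By (R) this ray bounds the positive sector. Using \eqref{bern} on the boundary rays, we are left with three cases:
\begin{itemize}
\item[(a)] $\psi_0=0$;
\item[(b)] $\psi_0=\psi_S$;
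\item[(c)] $\psi_0<0$ for $0<|\varphi|<2\pi/3$, with $|\nabla\psi_0|^2=2r$ there.
\end{itemize}
These three classes are at positive distances from each other in $C(\overline{B_1})$, and the set of blow-ups is connected. So all blow-ups belong to the same class.

In case (a), by (R), the cone $3y<-|x|$ does not meet $\Gamma$ near the origin. Then $\psi>0$ there, contrary to (C). In case (c) we have $\psi(\varepsilon y,y)<0$ for every $\varepsilon>0$ and all small $y>0$. So $X(y)=o(y)$, contrary to Theorem \ref{thm:drop}.

Thus (b) holds. By (R), the sets $\Gamma/r$ have no limit points in $y>0$, which gives $X(y)/y\to\infty$ as $y\to0+$. In $y<0$ they converge to the two sides of the Stokes corner. Their curvature there is locally bounded, by \eqref{growth} and Proposition \ref{p:reg}. So they converge in $C^1$, which gives $X(0-)=0$ and $X'(0-)=-\sqrt3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
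By Lemmas \ref{l:flat} and \ref{l:noneck} we may assume that there is a neck. By Lemma \ref{l:neck} and \eqref{flip}, we have $y_t<0<y_c$ and all necks lie on $y=0$. Hence $0<X<\pi$ on $(y_t,0)\cup(0,y_c)$, and (E1) follows. By Lemma \ref{l:neck}, a heavy neck makes the wave extreme at the crest, and a light neck makes it extreme at the trough.
\end{proof}

\section{Asymptotics for the drop}

Put $S(r)=\sup_{B_r}\psi^-$, where $B_r$ is centred at the origin and the supremum is taken over the fluid. We use two standard consequences of comparison with $r^{\pm\mu}\cos\mu\varphi$ in an annulus $r_1<r<r_2$. If $\{\psi<0\}$ is contained there in disjoint sectors of opening $\omega<\pi/\mu$, then $S(r_1)\le C(r_1/r_2)^\mu S(r_2)$. If it contains a sector of opening $\omega>\pi/\mu$, then on the bisector the value of $\psi^-$ at radius $2r_1$ is at least $c(r_1/r_2)^\mu$ times its value at radius $r_2/2$. Here $r_2\ge4r_1$, and the constants depend on $\omega$ and $\mu$.

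\begin{proof}[Proof of Theorem \ref{thm:asymp}{\rm(a)}]
There is no light neck, so $\psi<0$ at all light points. If the slice $\gamma\cap\{y=0\}$ were a segment, its inner points would be singular. The points just below them are light, since $X(0-)=0$, and this contradicts Lemma \ref{l:interior}. So the slice is the origin, and $X(0+)=0$.

By (E2) and (E3), the light fluid in $x>0$ is asymptotically the sector $\pi/2<\varphi<2\pi/3$, of opening $\pi/6$. Hence $S(r)=r^{6+o(1)}$, and $\psi^-=r^{6+o(1)}$ on the bisector.

Let $(X,y)\in\gamma$ be close to the origin with $y>0$, so that $y=o(X)$. The part of $\gamma$ above this point has length at least $X$ in $B_{3X}$, and $q_-\ge\sqrt{2y}$ on it. Therefore
\[
X\sqrt{2y}\le\int_{B_{3X}}\Delta\psi^-\le CS(6X)=X^{6+o(1)} .
\]
For the opposite bound consider the domains
\[
\big\{(x',y'):\ |x'-X|<X/3,\ \ -X/5<y'<h\big(1-16(x'-X)^2/X^2\big)\big\}.
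\]
For $h=0$ the closure lies in $\{\psi<0\}$. As $h$ increases, the domain first touches $\gamma$ for some $h\le y$, at a point $z'$ with $0<y'\le y$ and $|x'-X|<X/4$. It contains a disc of radius $X/20$ tangent at $z'$. The Harnack and Hopf lemmas give $\sqrt{2y}\ge q_-(z')\ge X^{5+o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:asymp}{\rm(b)}]
Consider extreme waves with $\sigma\le1$. By Lemma \ref{l:bounds}, $c\sigma\le a_-\le C\sigma$. Put
\[
L=\sup\{|z|:\ z\in\gamma,\ y>0\}.
\]
If the wave is extreme at the trough, then $\pi\le L\le C$. Otherwise the origin is singular and $L$ is comparable to $\operatorname{diam}K$. We claim that
\begin{equation}\label{nondeg}
S(2L)\ge cL^{3/2}.
\end{equation}
If not, then by \eqref{growth} and Lemma \ref{l:bounds} a sequence of functions $L^{-3/2}\psi(Lz)$ converges to a limit flow $\tilde\psi$ with $\tilde\psi^-=0$ in $B_2$. By (R) we have $y_c/L\to0$. So the rescaled arcs that start at the crest run along the segment $[0,1]\times\{0\}$ from left to right, and $\tilde\psi=0$ above this segment. The point $(\frac12,0)$ is therefore singular, and Lemma \ref{l:interior} contradicts Lemma \ref{l:cross} in small squares around it. This proves \eqref{nondeg}.

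By \eqref{linear} and \eqref{nondeg}, $L\le C\sigma^{2/3}$. So for small $\sigma$ the wave is extreme at the crest only, and \eqref{growth} gives $S(2L)\le CL^{3/2}$.

Fix $\varepsilon>0$. Call a dyadic number $r\in(L,r_0)$ \emph{good} if $|\varphi-2\pi/3|<\varepsilon$ on $\gamma\cap\{r/2\le|z|\le2r\}$, and \emph{bad} otherwise. We claim that the number of bad scales is bounded in terms of $\varepsilon$ and $d_\pm$.

Suppose not. Then there are waves and bad scales $r_k$ such that the annulus $r_k/k<|z|<kr_k$ lies in $L<|z|<r_0$ and contributes at most $C/k$ to \eqref{weiss}. Rescaling by $r_k$ gives a homogeneous even limit flow $\psi_0$. It has no interface in $y>0$, so it vanishes there, as its sectors have opening $120^\circ$. It is nonnegative on the negative $y$-axis, so it has no negative sector. Thus $\psi_0=0$ or $\psi_0=\psi_S$. In the first case, by (R), the rescaled arcs that leave the corner run to the right along the $x$-axis, contrary to Lemma \ref{l:cross}. In the second case (R) shows that $r_k$ is good for large $k$. The claim follows.

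On each run of consecutive good scales the light fluid lies between two sectors of openings $4\pi/3\pm2\varepsilon$, and we apply the comparison estimates above. Across the bad scales we use the monotonicity of $S$ and Harnack's inequality on the positive $y$-axis. By \eqref{linear} we have $S(r_0)\le C\sigma$ and $\psi^-(0,r_0)\ge c\sigma$. Altogether
\[
c_\varepsilon\,\sigma L^{3/4+C\varepsilon}\le\psi^-(0,2L)\le S(2L)\le C_\varepsilon\,\sigma L^{3/4-C\varepsilon}.
\]
Since $S(2L)$ is comparable to $L^{3/2}$ and $\varepsilon$ is arbitrary, $L=\sigma^{4/3+o(1)}$.
\end{proof}

\section{Existence of extreme waves}

It remains to prove Theorem \ref{thm:exist}. We write \eqref{trans} as an equation of Nekrasov type. Let $\mathcal X$ be the space of odd $2\pi$-periodic functions $\theta(t)$ of class $C^{1,\alpha}$. Let $\mathcal O\subset\mathcal X$ be the open set where $\int_0^\pi\cos\theta>0$ and the curve
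\[
z(t)=\pi\Big(\int_0^\pi\cos\theta\Big)^{-1}\int_0^te^{-i\theta}
\]
is simple. This curve is $2\pi$-periodic and symmetric about $x=0$. It determines the walls, since the conformal depth of a layer increases continuously from $0$ to $\infty$ as its wall recedes. It also determines the two flows with $a_\pm=1$. We denote their speeds on the curve by $\hat q_\pm$.

Let $\vartheta$ be the bounded continuous odd periodic function that is harmonic in both layers, vanishes on the walls, and satisfies
\[
\hat q_+^2\partial_n\vartheta_+-\sigma^2\hat q_-^2\partial_n\vartheta_-=\sin\theta .
\]
It is unique by Hopf's lemma. It exists by the estimate for \eqref{T} and the method of continuity, starting from the Neumann problem $\sigma=0$. Put $\mathcal T(\theta)=\vartheta\circ z$. The same estimate shows that $\mathcal T$ is locally bounded from $\mathcal O$ into $C^{2,\alpha}$. Together with uniqueness, this shows that $\mathcal T:\mathcal O\to\mathcal X$ is continuous and locally compact, and that $\mathcal T(\theta)=\mathcal T_0\theta+o(\|\theta\|)$, where
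\[
\mathcal T_0\sin kt=\lambda_k^{-1}\sin kt,\qquad\lambda_k=k(\coth kd_++\sigma^2\coth kd_-).
\]
The numbers $\lambda_k$ increase strictly, so they are simple characteristic values.

Suppose that $\theta=\lambda\mathcal T(\theta)$ with $\lambda>0$. Then $\lambda\vartheta$ is the flow angle in both layers, and \eqref{trans} holds with $a_+=\lambda^{-1/2}$ and $a_-=\sigma a_+$. After a vertical translation we obtain a solution of \eqref{sys}, which is smooth by iteration of the Schauder theory for \eqref{T}.

Let $\mathcal S$ be the closure in $\R\times\mathcal O$ of the set of solutions with $\theta\not\equiv0$, and let $\mathcal C$ be its component through $(\lambda_1,0)$. By Rabinowitz's theorem in its version for open sets \cite[Corollary 1.12]{Rab}, either $\mathcal C$ is not compact or it contains $(\lambda_k,0)$ for some $k\ge2$.

Let $\mathcal N\subset\mathcal S$ be the set of Stokes waves, for which $\lambda>0$ and $0<\theta<\pi$ on $(0,\pi)$. Let $\mathcal N'$ be its image under the shift $t\mapsto t+\pi$. A nontrivial limit of points of $\mathcal N$ has $\lambda>0$ and $0\le\theta\le\pi$ on $(0,\pi)$. As in \cite{Mak}, Hopf's lemma and \eqref{trans} make these inequalities strict. So the limit lies in $\mathcal N$.

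To see that $\mathcal N$ is open in $\mathcal S$, it suffices to show that $\theta_s\ne0$ at the crest and the trough. If $\theta_s=0$ at the crest, then $\nabla\theta_\pm=0$ there. Serrin's corner lemma \cite{Serrin71} then gives $\partial_{xy}\theta_+<0<\partial_{xy}\theta_-$. But differentiating \eqref{trans} gives $q_+^2\partial_{xy}\theta_+=q_-^2\partial_{xy}\theta_-$, a contradiction. The trough is treated by \eqref{flip}.

Along nontrivial solutions tending to $(\lambda_k,0)$, the limit points of $\theta/\|\theta\|$ in $\mathcal X$ are nonzero multiples of $\sin kt$. So these solutions eventually lie in $\mathcal N\cup\mathcal N'$ if $k=1$, and outside it if $k\ge2$. Hence $\mathcal N\cup\mathcal N'\cup\{(\lambda_1,0)\}$ is open and closed in $\mathcal S$, and contains $\mathcal C$. Therefore $\mathcal C$ is not compact.

By symmetry, the connected set $(\mathcal C\cap\mathcal N)\cup\{(\lambda_1,0)\}$ is not compact either. It contains a sequence of Stokes waves with no subsequence converging in $\R\times\mathcal O$. By Lemma \ref{l:bounds} the numbers $\lambda$ are bounded along it, so the first alternative of Theorem \ref{thm:main} cannot occur. A subsequence therefore converges to an extreme wave, and Theorem \ref{thm:exist} is proved. \qed

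\end{document}
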